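\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\font\russ=wncyr10
\def\sha{\hbox{\russ\char88}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bc}{\mathbf{c}}
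\newcommand{\bn}{\boldsymbol{\eta}}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Non-vanishing of $p$-adic heights]{Non-vanishing of $p$-adic heights for almost all elliptic curves of analytic rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Schneider's conjecture on the non-degeneracy of the cyclotomic $p$-adic height for almost all elliptic curves over $\QQ$ of analytic rank one, ordered by height. The bound for the exceptions has a power saving, and it holds simultaneously for all good ordinary primes $p\geq 5$ up to a small power of the height. The main step is a polynomial bound for rational points on a $p$-adic analytic surface defined by the sigma function of Mazur and Tate. We combine it with a first moment estimate and with the Birch and Swinnerton-Dyer formula in rank one, for which we rely on a recent preprint of OpenAI. We give two applications. Firstly, for each $p\geq5$, the conjecture of Mazur, Tate and Teitelbaum holds for at least $19/24$ of the elliptic curves with good ordinary reduction at $p$. Secondly, the non-anticyclotomic part of Mazur's growth number conjecture holds in analytic rank one outside a set of curves of density zero.
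\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and main results}
Let $E$ be an elliptic curve over $\QQ$ with good ordinary reduction at a prime $p$. Schneider \cite{Sch} conjectured that the canonical cyclotomic $p$-adic height pairing on $E(\QQ)$ is non-degenerate, that is, that the $p$-adic regulator $\Reg_p(E)$ is non-zero. The first non-trivial case is rank one, where the conjecture says that a generator has non-zero $p$-adic height. By the formula of Perrin-Riou \cite{PR}, this is exactly what is needed to pass from a simple zero of the complex $L$-function to a simple zero of the $p$-adic $L$-function.

For curves with complex multiplication, the rank one case was proved by Bertrand \cite{Ber}. Burungale and Disegni \cite{BD} proved generic non-vanishing in anticyclotomic families of CM abelian varieties. Much less is known without complex multiplication. The conjecture can be checked for a given pair $(E,p)$ by computation \cite{MST}. Wuthrich \cite{Wut} studied the analytic variation of the height along a section of an elliptic surface, which gives infinite families of examples. Curves with such an explicit point are rare, however. We know of no prime $p$ for which the conjecture had been proved for a positive proportion of the curves of rank one.

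In this paper we prove it for a proportion of $100\%$ of the curves of analytic rank one. Let $\cE(X)$ be the set of elliptic curves over $\QQ$ of naive height at most $X$. Its cardinality has order $X^{5/6}$, and a positive proportion of its members have analytic rank one by Bhargava and Skinner \cite{BSk}. Our main result is that {\it all but $O(X^{5/6-1/100})$ of the curves $E\in\cE(X)$ of analytic rank one satisfy $\Reg_p(E)\neq0$ for every prime $p$ of good ordinary reduction with $5\leq p\leq X^{1/4000}$} (see Theorem \ref{main} and Corollary \ref{main cor}).

This is deduced from a Diophantine statement which involves no $L$-functions and no condition on the rank. We show that {\it the curves in $\cE(X)$ which have a non-torsion point of N\'eron-Tate height at most $T$ and of $p$-adic height zero account for only $O_\varepsilon(p^{28}T^6X^\varepsilon)$ values of the $j$-invariant} (see Theorem \ref{count}).

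We give two applications. Firstly, for each $p\geq5$, {\it the $p$-adic Birch and Swinnerton-Dyer conjecture of Mazur, Tate and Teitelbaum \cite{MTT}, including its assertion on the order of vanishing, holds for at least $19/24$ of the curves with good ordinary reduction at $p$} (see Corollary \ref{MTT}). Secondly, for a fixed imaginary quadratic field $K$ and a fixed $p\geq5$ unramified in $K$, {\it outside a set of density zero, a $p$-ordinary curve of analytic rank one over $K$ has bounded Selmer corank in every non-anticyclotomic $\ZZ_p$-extension of $K$}, as predicted by Mazur \cite{Maz} (see Corollary \ref{growth}).

\begin{remark}
To bound the height of a generator, we need the analytic order of the Tate-Shafarevich group to be at least one. Theorem \ref{main} has this inequality as a hypothesis. Corollary \ref{main cor} removes it by means of the Birch and Swinnerton-Dyer formula of the preprint \cite{OAI}, which we recall as Theorem \ref{bsd}. That preprint is used only in Corollary \ref{main cor} and in \S\ref{sec app}. We do not prove Schneider's conjecture for any individual curve, nor in rank greater than one.
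\end{remark}

\subsection{General idea}
We outline the proof, ignoring factors $X^\varepsilon$ and the dependence on $p$.

If a point has $p$-adic height zero, then the square of the $p$-adic sigma function takes a rational value at a small multiple of it. Letting the curve and the point vary, we obtain rational points of logarithmic height about $T$ on a transcendental surface
$$g=G(w,s).$$
Here $w$ parametrizes the curve and has very small height, $s$ parametrizes the point, and $G=x\sigma^2$.

By the box principle, these points lie on one {\it irreducible} algebraic surface of controlled degree. The condition of having $p$-adic height zero is preserved by doubling, and this gives a second equation. Hence the points lie on algebraic curves whose degrees and logarithmic heights have sum about $T^3$.

The main difficulty is to bound the number of zeros of $G-g$ on such a curve. Along the curve, the heat equation for $\sigma$ expresses the derivative of $\varphi=\log(G/g)$ in terms of an elliptic logarithm and the $p$-adic Eisenstein series $E_2$. Eliminating the logarithm, we find an identity
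$$1=q_1\frac{d\varphi}{dw}+\cdots+q_4\frac{d^4\varphi}{dw^4}$$
whose coefficients are polynomials in $E_2$ with algebraic coefficients of controlled height. If $G-g$ had many zeros, it would be very small $p$-adically, and the identity would contradict the product formula. This leads to the bound $T^6$.

Finally, a first moment estimate shows that most curves of analytic rank one have a generator of height at most about $T=X^{1/8}$. Since $T^6=X^{3/4}$ is smaller than $X^{5/6}$, the result follows.

The use of auxiliary polynomials to count points on transcendental graphs goes back to Bombieri and Pila \cite{BP}, and our version is close to that of Surroca \cite{Sur}. Passing to an irreducible factor is a device of Gel'fond. Producing new equations from endomorphisms is familiar from the zero estimates of Masser and W\"ustholz. The moment estimate follows the method of Young \cite{You}.

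\subsection{Notation}
We write $E_{A,B}$ for the curve $y^2=x^3+Ax+B$ and set $\Delta(A,B):=4A^3+27B^2$. A pair $(A,B)\in\ZZ^2$ is {\it minimal} if no prime $\ell$ satisfies $\ell^4\mid A$ and $\ell^6\mid B$. We set
$$\cE(X):=\{E_{A,B}\mid (A,B)\text{ minimal},\ \Delta(A,B)\neq0,\ \max(4|A|^3,27B^2)\leq X\}.$$
The N\'eron-Tate height is denoted by $\hat h$, and the canonical cyclotomic $p$-adic height by $h_p$. Their normalizations will not matter.

The absolute logarithmic Weil height is denoted by $h$. We fix an embedding $\overline\QQ\subset\CC_p$. In \S\S\ref{sec sigma}--\ref{sec zero}, $|\cdot|$ is the absolute value of $\CC_p$ with $|p|=1/p$. If $(\beta_i)$ is a finite family of algebraic numbers which is permuted by $\operatorname{Gal}(\overline\QQ/\QQ)$, then
\begin{equation}\label{liouville}
\sum_i\log^+|\beta_i|\leq\sum_i h(\beta_i).
\end{equation}

For a non-zero $F\in\ZZ[x_1,\ldots,x_n]$, let $\len(F)$ be the sum of the archimedean absolute values of its coefficients, and let $M(F)$ be its Mahler measure. The latter is multiplicative, and
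\begin{equation}\label{mahler}
1\leq M(F)\leq\len(F)\leq 2^{\sum_i\deg_{x_i}F}M(F).
\end{equation}
We also use $h(F(\xi))\leq\log\len(F)+\sum_i(\deg_{x_i}F)h(\xi_i)$.

We write $Y\lesssim Z$ if $Y\leq C(\log X)^CZ$ with an absolute constant $C$. The letter $\varepsilon$ denotes an arbitrarily small positive number which may change from line to line, and constants implied by $\ll$ may depend on it. Throughout, $p\geq5$.

\section{The $p$-adic sigma function in families}\label{sec sigma}

In \S\ref{review} we recall the sigma function of Mazur and Tate. In \S\ref{diff} we compute its derivative along a moving point.

\subsection{Basic properties}\label{review}
Let $\cR$ be the $p$-adic completion of the ring obtained from $\ZZ_p[A,B]$ by inverting $\Delta$ and a lift of the Hasse invariant. Set $t:=-x/y$, and let $z=t+\cdots$ be the formal logarithm of $E_{A,B}$, so that $dz=dx/2y$. By Mazur and Tate \cite{MT} (see also \cite[Theorem 1]{BG}), there are a unique odd series $\sigma=t+\cdots\in\cR[[t]]$ and a unique $c\in\cR$ such that
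$$-\frac{d^2}{dz^2}\log\sigma=x+c.$$
We have $c=-E_2/12$, where $E_2$ is the $p$-adic modular form of weight two of Katz (see \cite{Kat} and \cite[\S1]{MST}). In terms of the Weierstrass series $\sigma_W$,
\begin{equation}\label{weierstrass}
\sigma=\sigma_W(z)\exp(-cz^2/2).
\end{equation}
In particular $\sigma(nP)^2=\psi_n(P)^2\sigma(P)^{2n^2}$, where $\psi_n$ is the division polynomial.

The series $x\sigma^2$ is even in $t$. With $S:=1/x$, we can therefore write
$$x\sigma^2=\cG(A,B,S)\in1+S\cR[[S]].$$

\begin{lemma}\label{basic}\
\begin{itemize}
\item[(i)] For $\nu\equiv1\pmod p$, we have $\cG(\nu^2A,\nu^3B,\nu^{-1}S)=\cG(A,B,S)$.
\item[(ii)] Set $U:=1-2AS^2-8BS^3+A^2S^4$ and $V:=4(1+AS^2+BS^3)$. Then
$$\cG(A,B,SV/U)=U\cdot\cG(A,B,S)^4.$$
\item[(iii)] If $A,B\in\ZZ_p$ define a curve with good ordinary reduction and $\Delta(A,B)\in\ZZ_p^\times$, then $\cG(A,B,S)$ is transcendental over $\QQ_p(S)$.
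\end{itemize}
\end{lemma}

\begin{proof}
(i) follows from (\ref{weierstrass}), since $\nu$ is a square and $c$ has weight two. (ii) follows from $x(2P)=xU/V$ and $\sigma(2P)^2=x^3V\sigma(P)^8$. If (iii) were false, then $d\log\sigma/dz$ would be algebraic over the function field of the curve. Its normalized trace would be a rational function with differential $-(x+c)\,dx/2y$. Such a function has a single simple pole, which is impossible in genus one.
\end{proof}

\subsection{Differential equations}\label{diff}
Consider the Serre derivation
$$\partial:=6B\frac{\partial}{\partial A}-\frac43A^2\frac{\partial}{\partial B},$$
which extends continuously to $\cR$. On the Tate curve we have $A=-E_4/48$ and $B=E_6/864$, and $\partial$ acts in weight $k$ by $q\frac{d}{dq}-\frac{k}{12}E_2$. Ramanujan's identity $q\frac{d}{dq}E_2=(E_2^2-E_4)/12$ and the $q$-expansion principle give
\begin{equation}\label{riccati}
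\partial c=c^2-A/3.
\end{equation}
Let $\partial$ act with $z$ fixed. The heat equation of Weierstrass reads
$$\partial\sigma_W=\frac12\frac{d^2\sigma_W}{dz^2}-\frac A6z^2\sigma_W.$$
Set $\zeta:=d\log\sigma_W/dz$. Dividing by $\sigma_W$ and differentiating twice in $z$, we obtain the classical formulas (see \cite{FS})
\begin{equation}\label{FS}
\partial\log\sigma_W=\frac{\zeta^2-x}{2}-\frac{Az^2}{6},\qquad
\partial\zeta=-\zeta x-y-\frac{Az}{3},\qquad
\partial x=2y\zeta+2x^2+\frac{4A}{3}.
\end{equation}

Now let $A,B,z$ be germs of analytic functions of one variable $w$. They may be complex, or they may be $p$-adic. In the second case we assume that $(A,B)$ comes from a homomorphism $\cR\to\ZZ_p\langle w\rangle$ and that $0<|z|<p^{-1/(p-1)}$, so that all the series above converge. Suppose that a derivation $f\mapsto f'=\kappa\,df/dw$ satisfies
\begin{equation}\label{flow}
A'=6B,\qquad B'=-\tfrac43A^2.
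\end{equation}
Let $(x,y)$ be the point with logarithm $z$, assume $y\neq0$, and set
\begin{equation}\label{rho mu}
\rho:=\frac{x'-2x^2-4A/3}{2y},\qquad\mu:=\rho'+x\rho+y.
\end{equation}
The function $\mu$ is a form of Manin's map \cite{Man}.

\begin{lemma}\label{derivatives}
We have $z''-Az/3=\mu$. In the $p$-adic case, with $\eta:=z'+cz$, we also have
$$c'=c^2-A/3,\qquad\eta'=\mu+c\eta,\qquad(\sigma^2)'/\sigma^2=\rho^2-x-\eta^2.$$
\end{lemma}

\begin{proof}
By the chain rule and (\ref{FS}), $x'=2y(\zeta+z')+2x^2+4A/3$. Hence $\rho=\zeta+z'$. In the same way $\zeta'=-x\rho-y-Az/3$, and so $z''=\rho'-\zeta'=\mu+Az/3$. The formula for $c'$ is (\ref{riccati}), and it gives
$$\eta'=\mu+Az/3+(c^2-A/3)z+cz'=\mu+c\eta.$$
Finally,
$$(\sigma_W^2)'/\sigma_W^2=\zeta^2-x-Az^2/3+2\zeta z'=\rho^2-x-z'^2-Az^2/3.$$
By (\ref{weierstrass}) we must subtract $(cz^2)'=(c^2-A/3)z^2+2czz'$, and the last formula follows.
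\end{proof}

\section{Rational points on the sigma surface}\label{sec surface}

In this section we state our bound for rational points (Theorem \ref{surface}). We then reduce it to a zero estimate on algebraic curves, which is proved in \S\ref{sec zero}.

\subsection{Notation and statement}
Let $X\geq p$ and $L:=\lceil4\log X\rceil$. Fix a curve $E_{A_0,B_0}\in\cE(X)$ with $A_0B_0\neq0$ and with good ordinary reduction at $p$. Its equation is minimal at $p$, because $p\geq5$. Set $v:=1+pw$, let $E_w$ be the curve $E_{A_0v,B_0v}$, and define
$$G(w,s):=\cG(A_0v,B_0v,ps)\in1+p\ZZ_p\langle w,s\rangle.$$

\begin{definition}
A point $(w,s,g)\in\QQ^3$ is {\it special} if $w,s\in p\ZZ_p$, $s\neq0$, $g=G(w,s)$, and $1/(ps)$ is not the abscissa of a torsion point of $E_w(\overline\QQ)$. For an integer $H\geq L$, let $\Sigma(H)$ be the set of special points with $h(w)\leq L$ and $h(s),h(g)\leq H$.
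\end{definition}

\begin{theorem}\label{surface}
The coordinate $w$ takes $\lesssim H^6$ values on $\Sigma(H)$.
\end{theorem}

In the proof we may assume that $\Sigma(H)$ is not empty.

\subsection{Auxiliary polynomials}

\begin{lemma}\label{auxiliary}
There is an irreducible $F\in\ZZ[w,s,g]$ which vanishes on $\Sigma(H)$ and satisfies
$$1\leq\deg_gF\lesssim H,\qquad\deg_sF\lesssim H,\qquad\deg_wF+\log\len(F)\lesssim H^2.$$
\end{lemma}

\begin{proof}
For a non-zero $F\in\ZZ[w,s,g]$, write $F(w,s,G(w,s))=\sum a_{ij}w^is^j$, and set
$$\|F\|:=\max_{i,j}|a_{ij}|p^{-i-j},\qquad
\fs(F):=\log M(F)+2L\deg_wF+2H(\deg_sF+\deg_gF).$$
Then $\|\cdot\|$ is multiplicative, and $\fs$ is additive and non-negative. Call $F$ {\it small} if $\|F\|e^{\fs(F)}<1$.

A small polynomial vanishes at each $\xi=(w,s,g)\in\Sigma(H)$. Indeed, the number
$$F(\xi)\den(w)^{\deg_wF}\den(s)^{\deg_sF}\den(g)^{\deg_gF}$$
is an integer. Its archimedean absolute value is at most $e^{\fs(F)}$ by (\ref{mahler}), and its $p$-adic absolute value is at most $\|F\|$. So it is zero. A small polynomial also involves $g$, since for $F\in\ZZ[w,s]$ we have
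$$\|F\|\geq p^{-\deg_wF-\deg_sF}\len(F)^{-1}\geq e^{-\fs(F)}.$$

We now construct a small polynomial. Set $D:=(11L)^3H+1$ and $N:=\lfloor10LDH/\log p\rfloor+1$. Consider the polynomials with $\deg_w<DH$, $\deg_s<D$ and $\deg_g<D$ whose coefficients are integers in $[0,e^{DH}]$. There are at least $\exp(D^4H^2)$ of them. The residues of the $a_{ij}$ modulo $p^{N-i-j}$, for $i+j<N$, take at most
$$p^{N^3}\leq\exp\left((11LDH)^3\right)<\exp(D^4H^2)$$
sets of values. Taking a difference, we find $F_0\neq0$ with $\|F_0\|\leq p^{-N}$ and
$$\fs(F_0)\leq DH+\log(D^3H)+2LDH+4DH\leq10LDH.$$
Thus $F_0$ is small. By multiplicativity, one of its irreducible factors $F$ is small. The bounds follow from $\fs(F)\leq\fs(F_0)$ and (\ref{mahler}).
\end{proof}

\begin{proposition}\label{two equations}
There are coprime polynomials $F,F^*\in\ZZ[w,s,g]$ vanishing on $\Sigma(H)$, with $F$ irreducible, such that both satisfy
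$$1\leq\deg_g\lesssim H,\qquad\deg+\log\len\lesssim H^2.$$
\end{proposition}

\begin{proof}
Regard $U$ and $V$ of Lemma \ref{basic}(ii) as elements of $\ZZ[w,s]$, and define
$$\Phi(w,s,g):=(w,sV/U,Ug^4).$$
This map is induced by doubling on $E_w$. It preserves special points, at which $U$ is a $p$-adic unit. It maps $\Sigma(H)$ into $\Sigma(C_0H)$ for an absolute integer $C_0\geq1$. Let $F$ be given by Lemma \ref{auxiliary} for $C_0H$, and set $F^*:=U^{\deg_sF}\cdot(F\circ\Phi)$. Both polynomials vanish on $\Sigma(H)$ and satisfy the stated bounds.

Suppose that $F$ divides $F^*$, and take $\xi=(w_0,s_0,g_0)\in\Sigma(H)$. By induction, $F$ vanishes at $\Phi^k(\xi)$ for all $k\geq0$. These points have distinct $s$-coordinates, by the non-torsion condition. Hence $F(w_0,s,G(w_0,s))\in\ZZ_p\langle s\rangle$ has infinitely many zeros, and so it is zero. Lemma \ref{basic}(iii) now gives $F(w_0,s,g)=0$ identically. This is impossible, since $F$ is irreducible and involves $g$.
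\end{proof}

\subsection{Reduction to curves}
The irreducible components over $\QQ$ of $F=F^*=0$ are curves. Call a component $C$ {\it horizontal} if $w$ is non-constant on it. In that case let $\Gamma_C\in\ZZ[w,s]$ be an irreducible equation of its projection to the $(w,s)$-plane, and let $e_C$ be the degree of $C$ over that projection. For $0\neq\Gamma\in\ZZ[w,s]$, set
$$\ft(\Gamma):=\deg\Gamma+\log M(\Gamma).$$

\begin{lemma}\label{bezout}
We have $\sum_Ce_C\,\ft(\Gamma_C)\lesssim H^3$, where $C$ runs over the horizontal components.
\end{lemma}

\begin{proof}
Let $\Pi\neq0$ be the resultant of $F$ and $F^*$ with respect to $g$. Its expression as a Sylvester determinant gives $\ft(\Pi)\lesssim H^3$. Fix $\Gamma$, and let $e$ be the sum of the $e_C$ with $\Gamma_C=\Gamma$. Over the function field of $\Gamma=0$, the polynomial $F$ is non-zero, and $F$ and $F^*$ have a common divisor of degree $e$ in $g$. The Sylvester matrix therefore has corank at least $e$ modulo $\Gamma$, so $\Gamma^e$ divides $\Pi$. The claim follows because $\ft$ is additive and non-negative.
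\end{proof}

\begin{proposition}\label{zero estimate}
A horizontal component $C$ contains $\lesssim H^3e_C\,\ft(\Gamma_C)$ special points.
\end{proposition}

We prove this in the next section. Granting it, we can finish the count.

\begin{proof}[Proof of Theorem \ref{surface}]
By Lemma \ref{bezout} and Proposition \ref{zero estimate}, the horizontal components contain $\lesssim H^6$ special points. If $w=w_0\in\QQ$ is constant on a component and $s$ is not, then $w-w_0$ divides $\Pi$. This gives $\lesssim H^3$ values of $w$. If both $w$ and $s$ are constant, then $(w,s)$ is a common zero of the coefficients of $F$ as a polynomial in $g$. These coefficients have no common factor, so there are at most $(\deg F)^2\lesssim H^4$ such zeros.
\end{proof}

\section{A zero estimate}\label{sec zero}

This section contains the proof of Proposition \ref{zero estimate}. After fixing notation in \S\ref{zero notation}, we prove a differential identity in \S\ref{sec identity}. In \S\ref{sec jensen} we use it to count zeros.

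\subsection{Notation}\label{zero notation}
Write $\Gamma=\Gamma_C$ and $e=e_C$. We may assume that $C$ contains a special point. Then $s$ and $g$ are non-zero in $\QQ(C)$, and $1/(ps)$ is not the abscissa of a torsion point of $E_w$ over $\overline{\QQ(C)}$.

Regard $F$ modulo $\Gamma$ as a non-zero polynomial in $g$, and let $a\in\ZZ[w,s]$ be the coefficient of $F$ which gives its leading term. Let $m\geq1$ be the multiplicity of $g\in\QQ(C)$ as a root. Set
$$Q:=\frac{\partial^{m-1}F}{\partial g^{m-1}},\qquad J:=\Gamma_sQ_g,$$
where subscripts denote partial derivatives. On $C$ we have $\Gamma=Q=0$ and $J\not\equiv0$, so that
\begin{equation}\label{tangent}
\frac{ds}{dw}=-\frac{\Gamma_w}{\Gamma_s},\qquad
\frac{dg}{dw}=-\frac{1}{Q_g}\left(Q_w+Q_s\frac{ds}{dw}\right).
\end{equation}

We rescale the family so that its discriminant is constant. Let $\widetilde C\to C$ be the cover of degree $12$ obtained by adjoining $\lambda$ and $y$, where
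$$\lambda^6=\frac{\Delta(A_0,B_0)}{\Delta(A_0v,B_0v)},\quad
A:=\lambda^2A_0v,\quad B:=\lambda^3B_0v,\quad x:=\frac{\lambda}{ps},\quad y^2=x^3+Ax+B.$$
It is defined over $\QQ$ and is \'etale outside a finite set. It may be reducible. Define a derivation by
$$f':=\frac{2v\,\Delta(A_0,B_0)}{3pAB}\,\frac{df}{dw}.$$
Since $4A^3+27B^2$ is constant and $A^3/B^2$ is a constant multiple of $v$, we have
$$12A^2A'+54BB'=0,\qquad\frac{3A'}{A}-\frac{2B'}{B}=\frac{2\Delta(A,B)}{3AB}.$$
The unique solution of this system is (\ref{flow}).

Call a rational function on $\widetilde C$ {\it controlled} if it is obtained by an absolutely bounded number of field operations from
$$1,\ p,\ A_0,\ B_0,\ w,\ s,\ g,\ \lambda,\ y$$
and from the partial derivatives of bounded order of $\Gamma$ and $Q$. By (\ref{tangent}), derivatives of bounded order of controlled functions are controlled.

\begin{lemma}\label{controlled}
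Let $q$ be controlled. Outside a finite subset of $\widetilde C(\overline\QQ)$, its values satisfy
$$h(q)\lesssim H^3\left(1+h(w)+h(s)\right).$$
\end{lemma}

\begin{proof}
Set $h_0:=1+h(w)+h(s)$. Clearly $h(\lambda),h(y)\lesssim h_0$. Where $a\neq0$, the number $g$ is a root of the non-zero polynomial $F(w,s,\cdot)$, and so $h(g)\lesssim H^2h_0$. The values of the derivatives of $Q$ therefore have height $\lesssim H^2h_0+H\,h(g)\lesssim H^3h_0$. The same bound holds for the derivatives of $\Gamma$, by Lemma \ref{bezout} and (\ref{mahler}). A bounded number of field operations preserves it.
\end{proof}

\subsection{A differential identity}\label{sec identity}
Define $\rho$ and $\mu$ on $\widetilde C$ by (\ref{rho mu}), and set
$$R:=\rho^2-x+\frac{x'}{x}-\frac{g'}{g}.$$
These functions are controlled. Let $K$ be the function field of a component of $\widetilde C$. Let $\cM$ be the $K$-vector space with basis $\one,\bc,\bn$. We equip it with the additive operator $\nabla$ determined by $\nabla(fn)=f'n+f\nabla n$ and
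$$\nabla\one=-\bc,\qquad\nabla\bc=-\frac A3\one,\qquad\nabla\bn=\mu\one.$$
By Lemma \ref{derivatives}, these are the formulas for the operator $f\mapsto f'-cf$ on the germs $1,c,\eta$.

\begin{lemma}\label{cyclic}
Set $n:=2\mu\bn+2R\bc-R'\one$. Then $n,\nabla n,\nabla^2n$ form a basis of $\cM$.
\end{lemma}

\begin{proof}
Embed $K$ in a field of germs of complex meromorphic functions of $w$. The curve $E_{A,B}$ over $K$ is not isotrivial, and $(x,y)$ is not torsion. Let $z$ be a complex elliptic logarithm of this point. Every logarithm satisfies $z''-Az/3=\mu$, by Lemma \ref{derivatives}. Hence the periods span the solutions of $\omega''=A\omega/3$ over $\CC$. We use two known facts.
\begin{itemize}
\item[(a)] The monodromy group of the periods has finite index in ${\rm SL}_2(\ZZ)$, so it fixes no line. Thus no solution $\omega\neq0$ has $\omega'/\omega\in K$.
\item[(b)] A logarithm of a non-torsion section of a non-isotrivial elliptic scheme is transcendental over the field generated by the periods and the functions on the base (see \cite[Theorem 3]{And}). Thus no $\beta\in K$ satisfies $\beta''-A\beta/3=-\mu$, for then $z+\beta$ would be a linear combination of periods. In particular $\mu\neq0$.
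\end{itemize}

The subspace $\cN:=K\one+K\bc$ is $\nabla$-stable, and it contains no stable line. Indeed, such a line would be spanned by some $\bc+\alpha\one$, and stability would give $\alpha'+\alpha^2=A/3$. A germ $\omega\neq0$ with $\omega'=\alpha\omega$ would then contradict (a).

Let $\cM_1$ be the span of $n,\nabla n,\nabla^2n$. It is stable, because $\dim\cM=3$. It is not contained in $\cN$, because $\mu\neq0$. Suppose $\cM_1\neq\cM$. Then $\cM_1\cap\cN=0$, and $\cM_1$ is spanned by an element $\bn+\alpha\one+\beta\bc$. Since $\nabla$ maps this element into $\cN$, it kills it:
$$\left(\mu+\alpha'-\tfrac13A\beta\right)\one+(\beta'-\alpha)\bc=0.$$
Hence $\beta''-A\beta/3=-\mu$, which contradicts (b).
\end{proof}

Let $C^\circ$ be the set of points of $C(\CC_p)$ with $|w|,|s|\leq1$. On it we consider
$$f:=G(w,s)-g,\qquad d\varphi:=\frac{dG}{G}-\frac{dg}{g}.$$
For $\xi\in C^\circ$ outside a finite set, choose a point $\tilde\xi\in\widetilde C$ above $\xi$ with $|\lambda-1|<1$. Then $w$ is a local coordinate at $\tilde\xi$, and $\lambda$ is given there by a series in $1+p\ZZ_p\langle w\rangle$. The formal logarithm of $(x,y)$ satisfies
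$$|z|=|x|^{-1/2}\leq p^{-1/2}<p^{-1/(p-1)}.$$
So Lemma \ref{derivatives} applies to the germs at $\tilde\xi$. Moreover $|c|\leq1$, and $G=x\sigma^2$ by Lemma \ref{basic}(i).

\begin{proposition}\label{identity}
There are controlled functions $q_{ij}$ such that, for all $\xi\in C^\circ$ outside a finite set, we have an identity of germs at $\tilde\xi$:
$$1=\sum_{i=1}^4\sum_{j=0}^3q_{ij}\,c^j\,\frac{d^i\varphi}{dw^i}.$$
\end{proposition}

\begin{proof}
By Lemma \ref{derivatives} we have $\varphi'=R-\eta^2$, and therefore
$$-\varphi''+2c\varphi'=2\mu\eta+2Rc-R'.$$
The right hand side is the image of $n$ under $(\one,\bc,\bn)\mapsto(1,c,\eta)$. By Lemma \ref{cyclic} and Cramer's rule,
$$\one=b_0n+b_1\nabla n+b_2\nabla^2n$$
with controlled functions $b_k$. Pass to germs, where $\nabla$ becomes $f\mapsto f'-cf$. Expanding with $c'=c^2-A/3$ gives the identity.
\end{proof}

Let $\mathcal Q$ be the list of controlled functions consisting of the $q_{ij}$, $1/J$ and $1/a$. For $1/a$ the word is used loosely: what we need is the bound of Lemma \ref{controlled}, which holds because $a$ is a coefficient of $F$. We set
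$$\Lambda(\tilde\xi):=\log p+\sum_{q\in\mathcal Q}\log^+|q(\tilde\xi)|.$$

\begin{corollary}\label{lower bound}
The following holds for all $\xi\in C^\circ$ outside a finite set. If $f$ has no zero on $C^\circ$ at distance at most $p^{-2}$ from $\xi$, then
$$-\log|a(\xi)f(\xi)|\leq8\Lambda(\tilde\xi).$$
\end{corollary}

\begin{proof}
We may assume that $\delta:=|f(\xi)|<1$. Then $|g(\xi)|=1$, so $\xi$ has integral coordinates. Set $r:=p^{-2}|J(\xi)|^2$. By Hensel's lemma, the equations $\Gamma=Q=0$ have an analytic solution $(s(w),g(w))$ through $\xi$ on the disc $|w-w(\xi)|\leq r$. It stays at distance at most $r/|J(\xi)|\leq p^{-2}$ from $\xi$. It lies on $C$, because $\Gamma=Q=0$ is smooth at $\xi$.

The function $f$ has no zero on this disc, so $|f|=\delta$ throughout. Also $|g|=1$ there. Since $G/g=1+f/g$, Cauchy's inequalities give $|d^i\varphi/dw^i|\leq\delta r^{-i}$ for $i\geq1$. Proposition \ref{identity} now yields
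$$1\leq\delta r^{-4}\max_{i,j}|q_{ij}(\tilde\xi)|.$$
Taking logarithms gives the claim.
\end{proof}

\subsection{Counting zeros}\label{sec jensen}

\begin{proof}[Proof of Proposition \ref{zero estimate}]
Take $Z$ distinct special points on $C$. We shall push $f$ forward to a disc, and then estimate it from above and below at well-chosen points.

Let $n_1\neq p$ be a large prime. For each primitive $n_1$-th root of unity $\alpha$, set $u:=w+\alpha s$. We choose $n_1$ so large that, for every such $\alpha$:
\begin{itemize}
\item $u$ is non-constant on each geometric component of $C$;
\item $u$ separates the $Z$ given points;
\item the homogeneous part of highest degree of $\Gamma\bmod p$ does not vanish at the reduction of $(-\alpha,1)$.
\end{itemize}
Each condition excludes only finitely many roots of unity of order prime to $p$.

The function $ag$ on $C$ is integral over $\ZZ[w,s]$. Consider the subring $\QQ[w,s,ag]$ of $\QQ(C)$ and the affinoid algebra
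$$\cA:=\QQ[w,s,ag]\otimes_{\QQ[w,s]}\CC_p\langle w,s\rangle.$$
Every point of $C^\circ$ gives a point of $\cA$, and this is a bijection outside finite sets. By the third condition, $\Gamma(u-\alpha s,s)$ is distinguished in $s$. So $\cA$ is finite over $\CC_p\langle u\rangle$, by Weierstrass preparation. It is torsion-free, by the first condition and the flatness of $\CC_p\langle w,s\rangle$ over $\CC_p[w,s]$. Hence it is free.

Let $N_\alpha\in\CC_p\langle u\rangle$ be the norm of $af=aG-ag\in\cA$. Its value at $u_0$ is the product, with multiplicities, of the values of $af$ above $u_0$. In particular $|N_\alpha|\leq1$ on the unit disc. We have $N_\alpha\neq0$. Otherwise $f$ would vanish on a component of $\cA$, hence so would $d\varphi$, contrary to Proposition \ref{identity}. The given points yield $Z$ distinct zeros of $N_\alpha$ in the disc $|u|\leq1/p$. Dividing by the corresponding linear factors, we obtain
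\begin{equation}\label{schwarz}
|N_\alpha(u_0)|\leq p^{-Z}\qquad\text{for }|u_0|\leq1/p.
\end{equation}

Let $n_2\neq p$ be a second prime, and let $\vartheta$ run over the primitive $n_2$-th roots of unity. The discs $|u-p\vartheta|\leq p^{-2}$ attached to distinct roots of unity of order prime to $p$ are disjoint. So, if $n_2$ is large, then for every $\alpha$ and $\vartheta$ this disc contains no zero of $N_\alpha$ and no branch point of $u$. It also contains no image of the finitely many points excluded in \S\S\ref{zero notation} and \ref{sec identity}. By (\ref{schwarz}) and Corollary \ref{lower bound},
\begin{equation}\label{each pair}
Z\log p\leq8\sum_{\tilde\xi\in\Omega(\alpha,\vartheta)}\Lambda(\tilde\xi),
\qquad\Omega(\alpha,\vartheta):=\{\tilde\xi\in\widetilde C(\overline\QQ)\mid w+\alpha s=p\vartheta\}.
\end{equation}
Here we have added non-negative terms for the remaining points of $\Omega(\alpha,\vartheta)$.

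The set of all triples $(\alpha,\vartheta,\tilde\xi)$ is Galois stable. We average (\ref{each pair}) over $(\alpha,\vartheta)$, and apply (\ref{liouville}) and Lemma \ref{controlled}. This gives
$$Z\lesssim H^3\max_{\alpha,\vartheta}\sum_{\tilde\xi\in\Omega(\alpha,\vartheta)}\left(1+h(w(\tilde\xi))+h(s(\tilde\xi))\right).$$
The numbers $s(\tilde\xi)$ are roots of the non-zero polynomial $\Gamma(p\vartheta-\alpha s,s)$. For $n_2$ large, each root occurs at most $12e$ times. The coefficients of this polynomial are algebraic integers. Under every complex embedding, their absolute values have sum at most $\len(\Gamma)(2p)^{\deg\Gamma}$. Hence the heights of its roots have sum $\lesssim\ft(\Gamma)$. Finally, $h(w)\leq h(s)+\log2p$ at these points. The sum above is therefore $\lesssim e\,\ft(\Gamma)$, which proves the proposition.
\end{proof}

\section{The first moment of central derivatives}\label{sec moment}

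This section is independent of the previous ones, and its notation is local. Here $|\cdot|$ is the archimedean absolute value, $e(x):=e^{2\pi ix}$, and $d(n)$ is the divisor function.

\begin{theorem}\label{moment}
The sum of $L'(E,1)$ over the curves $E\in\cE(X)$ of root number $-1$ is $\ll X^{7/8+\varepsilon}$.
\end{theorem}

\begin{remark}
Young \cite{You} studies the first moment of the central values $L(E,1)$ in essentially this family. The unbalanced functional equation, the Fourier transform in Lemma \ref{fourier} and the use of additive reciprocity all come from his work. We give a full proof because we need derivatives and the whole of $\cE(X)$. We have not tried to obtain the best exponent.
\end{remark}

\subsection{Preliminary estimates}
For $(A,B)\in\ZZ^2$ and a prime $\ell\geq5$, set
$$\lambda_{A,B}(\ell):=-\ell^{-1/2}\sum_{x\bmod\ell}\left(\frac{x^3+Ax+B}{\ell}\right).$$
Define $\lambda_{A,B}(n)$ by
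$$\sum_n\lambda_{A,B}(n)n^{-s}=\prod_{\ell\geq5}\left(1-\lambda_{A,B}(\ell)\ell^{-s}+\one_{\ell\nmid\Delta(A,B)}\,\ell^{-2s}\right)^{-1}.$$
We have $|\lambda_{A,B}(n)|\leq d(n)$. We write each $n$ prime to $6$ as $n=rm$, where $r$ is powerful, $m$ is squarefree and $(r,m)=1$. Let $r_0$ be the radical of $r$. Then
\begin{equation}\label{powerful}
r_0^2\leq r,\qquad\sum_{r\leq Y}d(r)r^{-1/2}\ll Y^\varepsilon.
\end{equation}
The number $\lambda_{A,B}(n)$ depends only on $(A,B)$ modulo $q:=r_0m$. Set
$$\gamma_n(h,k):=q^{-2}\sum_{A,B\bmod q}\lambda_{A,B}(n)\,e\left(\frac{hA+kB}{q}\right).$$

\begin{lemma}\label{fourier}
We have $\gamma_n(h,k)=0$ unless $(k,m)=1$. In that case
$$\gamma_n(h,k)=\frac{\theta}{m}\,e\left(-\frac{h^3\,\overline{r_0k^2}}{m}\right),$$
where $|\theta|\leq d(r)$, and $\theta$ depends on $h$ only through its class modulo $r_0$.
\end{lemma}

\begin{proof}
Suppose that $n=\ell$ is prime. The sum over $B$ is a Gauss sum, which vanishes if $\ell\mid k$. Otherwise the sum over $A$ forces $x\equiv h\bar k$. We obtain $\ell^{-1}e(-h^3\bar k^2/\ell)$, times a factor of modulus one which is independent of $h$. The general case follows from the Chinese remainder theorem, with the trivial bound for the factor modulo $r_0$.
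\end{proof}

\begin{lemma}\label{sieve}
If $|c_n|\leq n^{-1/2}$, then for every $A\in\ZZ$ and $Y\geq1$ we have
$$\sum_{|B|\leq2X^{1/2}}\Big|\sum_{n\leq Y}c_n\lambda_{A,B}(n)\Big|\ll Y^\varepsilon\left(X^{1/2}+X^{1/4}Y\right).$$
\end{lemma}

\begin{proof}
By Lemma \ref{fourier}, the function $B\mapsto\lambda_{A,B}(m)$ is a combination of the $e(kB/m)$ with $(k,m)=1$. The squared moduli of its coefficients have sum at most $d(m)^2$. For fixed $r$, the large sieve inequality gives
$$\sum_{|B|\leq2X^{1/2}}\Big|\sum_mc_{rm}\lambda_{A,B}(m)\Big|^2\ll\left(X^{1/2}+Y^2\right)Y^\varepsilon r^{-1}.$$
Apply Cauchy's inequality and sum over $r$ with (\ref{powerful}).
\end{proof}

\begin{lemma}\label{cubes}
Let $1\leq H,K,r_0\leq X$, with $r_0$ squarefree. Let $\nu(Q)$ be the number of pairs of integers $|h|,|h'|\leq H$ with $h^3\equiv h'^3\pmod Q$. Then
$$\sum_{1\leq k\leq K}\nu(r_0k^2)^{1/2}\ll X^\varepsilon\left(KH^{1/2}+Hr_0^{-1/2}\right).$$
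\end{lemma}

\begin{proof}
For a non-zero pair, write $(h,h')=g(h_1,h_1')$ with $h_1,h_1'$ coprime, and set $Q_1:=Q/(Q,g^3)$. Then $h_1'\equiv\omega h_1\pmod{Q_1}$, where $\omega$ is one of the $O(Q^\varepsilon)$ cube roots of unity modulo $Q_1$. Hence
$$\nu(r_0k^2)\ll X^\varepsilon\Big(H+\frac{H^2}{r_0k^2}\sum_{g\leq H}\frac{(r_0,g)(k^2,g^3)}{g^2}\Big).$$
Write $g=ab^2$ with $a$ squarefree. The largest integer whose square divides $g^3$ is $ab^3$. Therefore
$$\sum_{k<2K_1}(k^2,g^3)\leq\sum_{t\mid g^3}t\cdot\#\{k<2K_1: t\mid k^2\}\ll X^\varepsilon K_1ab^3.$$
Since $\sum_{a,b\leq H}(r_0,a)(r_0,b)/(ab)\ll X^\varepsilon$, we obtain
$$\sum_{K_1\leq k<2K_1}\nu(r_0k^2)\ll X^\varepsilon\left(K_1H+\frac{H^2}{r_0K_1}\right).$$
The claim follows from Cauchy's inequality on each dyadic range.
\end{proof}

\subsection{A smoothed sum}
Fix a smooth function $W\geq0$, supported in $[-2,2]$ and equal to one on $[-1,1]$. Set
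$$U:=X^{17/24},\qquad\Psi(y):=\int_y^\infty e^{-t}\frac{dt}{t},\qquad
S(A,B):=\sum_n\frac{\lambda_{A,B}(n)}{\sqrt n}\,\Psi\left(\frac nU\right).$$

\begin{proposition}\label{smoothed}
We have
$$\sum_{A,B\in\ZZ}W(AX^{-1/3})\,W(BX^{-1/2})\,S(A,B)\ll X^{7/8+\varepsilon}.$$
\end{proposition}

\begin{proof}
Terms with $n>UX^\varepsilon$ are negligible, and $\Psi(n/U)\ll\log X$. The terms with $m=1$ contribute $\ll X^{5/6+\varepsilon}$, by (\ref{powerful}). For the others, Poisson summation turns the weighted sum of $\lambda_{A,B}(n)$ into
$$X^{5/6}\sum_{h,k\in\ZZ}\gamma_n(h,k)\,\widehat W\left(\frac{hX^{1/3}}{q}\right)\widehat W\left(\frac{kX^{1/2}}{q}\right).$$

Fix $r$ and a dyadic range $M\leq m<2M$, so that $r_0^2M\leq UX^\varepsilon$. By Lemma \ref{fourier} and the decay of $\widehat W$, we may restrict to
$$|h|\leq H:=r_0MX^{-1/3+\varepsilon},\qquad0<|k|\leq K:=r_0MX^{-1/2+\varepsilon}.$$
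We may assume $K\geq1$. Then $r_0\leq X^{5/24+\varepsilon}$, and so
$$\delta:=r_0^3M/X\leq X^{-1/12+\varepsilon}.$$
Set $Q:=r_0k^2$. We have $Q/M\leq X^\varepsilon\delta<1$.

We use the congruence $-\overline Q/m\equiv\overline m/Q-1/(mQ)\pmod1$. The contribution of $(r,M)$ is $\ll X^{5/6+\varepsilon}r^{-1/2}\mathcal T$, where
$$\mathcal T:=M^{-3/2}\sum_{0<|k|\leq K}\ \sum_{b\bmod r_0}\ \sum_{\substack{M\leq m<2M\\(m,Q)=1}}
\Big|\sum_{\substack{|h|\leq H\\h\equiv b\ (r_0)}}\psi_h(m)\,e\left(\frac{h^3\overline m}{Q}\right)\Big|$$
and
$$\psi_h(m):=\widehat W\left(\frac{hX^{1/3}}{r_0m}\right)e\left(-\frac{h^3}{mQ}\right).$$

Cut the range of $m$ into $O(M/Q)$ intervals of length $Q$. On each of them, $\psi_h$ varies by $\ll Q/M+H^3/M^2\ll X^\varepsilon\delta$. Replacing $\psi_h(m)$ by its value at the left end point changes $\mathcal T$ by
$$\ll X^\varepsilon M^{-1/2}KH\delta\ll(r_0^2M)^{5/2}X^{-11/6+\varepsilon}\ll1.$$
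On each interval the classes $\overline m\bmod Q$ are distinct. By Cauchy's inequality and orthogonality, the sum over $b$ and over $m$ in one interval is then $\ll Q\,(r_0\nu(Q))^{1/2}$. Lemma \ref{cubes} gives
\begin{align*}
\mathcal T&\ll1+X^\varepsilon M^{-1/2}\left(r_0^{1/2}KH^{1/2}+H\right)\\
&\ll1+X^\varepsilon\left(r_0^2MX^{-2/3}+(r_0^2M)^{1/2}X^{-1/3}\right)\ll X^{1/24+\varepsilon}.
\end{align*}
Summing over $M$ and $r$ with (\ref{powerful}) completes the proof.
\end{proof}

\subsection{The functional equation}

\begin{proof}[Proof of Theorem \ref{moment}]
We may assume that $X$ is large. Consider the pairs $(A,B)$ in the support of the sum in Proposition \ref{smoothed}. There are $O(X^{1/6})$ pairs with $\Delta(A,B)=0$. They contribute $\ll X^{1/6}U^{1/2+\varepsilon}$, so we discard them.

Write any other pair as $(u^4A_1,u^6B_1)$ with $u\geq1$ and $(A_1,B_1)$ minimal. Set $E:=E_{A_1,B_1}$. Its conductor satisfies $N\ll Xu^{-12}$. We have
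$$\sum_n\lambda_{A,B}(n)n^{-1/2-s}=P(s)L(E,1+s),$$
where $P(s)$ is the product of the inverse Euler factors at the primes dividing $6u$. The function
$$\Lambda(s):=(\sqrt N/2\pi)^s\,\Gamma(1+s)L(E,1+s)$$
is entire and satisfies $\Lambda(s)=\pm\Lambda(-s)$, the sign being the root number. The Mellin transform of $\Psi$ is $\Gamma(1+s)/s^2$. Shifting the contour, we obtain $S(A,B)=R(A,B)\pm I(A,B)$, where
\begin{align*}
R(A,B)&:=\frac{d}{ds}\Big[P(s)\Lambda(s)\big(2\pi U/\sqrt N\big)^s\Big]_{s=0},\\
I(A,B)&:=\frac1{2\pi i}\int_{(2)}P(-s)\left(\frac{N}{4\pi^2U}\right)^s\Gamma(1+s)L(E,1+s)\,\frac{ds}{s^2}.
\end{align*}

We claim that $R(A,B)\geq0$. We have $P(0)>0$, and $P(0)\geq1/6$ if $u=1$. If the root number is $+1$, then
$$R(A,B)=P(0)L(E,1)\left(\log\frac{2\pi U}{\sqrt N}+\frac{P'(0)}{P(0)}\right).$$
Here $L(E,1)\geq0$ by \cite{Guo}. The logarithm is $\gg\log X$, whereas
$$P'(0)/P(0)\ll\sum_{\ell\mid6u}\ell^{-1/2}\log\ell=o(\log X).$$
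If the root number is $-1$, then $R(A,B)=P(0)L'(E,1)$. It is well known that $L'(E,1)\geq0$ in this case, by \cite{GZ} and \cite{Guo} applied with a non-vanishing quadratic twist. This proves the claim. In view of Proposition \ref{smoothed}, it remains to show that $\sum|I(A,B)|\ll X^{7/8+\varepsilon}$.

The function $L(E,1+s)$ is the product of $\sum_n\lambda_{A_1,B_1}(n)n^{-1/2-s}$ and the Euler factors at $2$ and $3$. These factors are holomorphic and bounded for $\operatorname{Re}s\geq0$. Split the series into dyadic blocks $Y\leq n<2Y$, and set $V:=X/U=X^{7/24}$. We integrate a block on the line $\operatorname{Re}s=\sigma$, where $\sigma=\varepsilon$ if $Y\leq V$ and $\sigma=2$ otherwise. On this line,
$$|P(-s)|N^\sigma\ll X^\varepsilon u^{2\sigma}N^\sigma\ll X^{\sigma+\varepsilon}.$$
The block therefore contributes
$$\ll X^\varepsilon\left(\frac VY\right)^\sigma\int_{-\infty}^\infty e^{-|t|}\,
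\Big|\sum_{Y\leq n<2Y}\frac{\lambda_{A_1,B_1}(n)}{\sqrt n}\left(\frac Yn\right)^{\sigma+it}\Big|\,dt.$$
There are $O(X^{1/3})$ pairs $(u,A_1)$. We sum over $B_1$ by Lemma \ref{sieve}, and then over $Y$. This gives
$$\sum|I(A,B)|\ll X^{1/3+\varepsilon}\left(X^{1/2}+X^{1/4}V\right)\ll X^{7/8+\varepsilon},$$
as required.
\end{proof}

\section{A conjecture of Schneider}\label{sec main}

We now combine Theorems \ref{surface} and \ref{moment}. In \S\ref{sec count} we count curves having a point of $p$-adic height zero, and in \S\ref{sec rank one} we deduce the main result.

\subsection{Points of $p$-adic height zero}\label{sec count}
Let $E=E_{A,B}\in\cE(X)$ have good ordinary reduction at $p$. The abscissa $x_{\min}$ of a global minimal equation satisfies $x=u^2x_{\min}+r$, with $u\mid6$ and $r\in\ZZ$. The sigma function of that equation is $u\sigma$. Suppose that a non-torsion point $P\in E(\QQ)$ reduces to the origin at $p$, and to the identity component of the N\'eron model at every prime. Then, up to a fixed non-zero constant,
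\begin{equation}\label{height formula}
h_p(P)=\log_p\left(\frac{u^2\sigma(P)^2}{\den(x_{\min}(P))}\right)
\end{equation}
(see \cite[\S1]{MST}). The argument of the logarithm lies in $\ZZ_p^\times$.

\begin{theorem}\label{count}
Let $5\leq p\leq X$ and $T\geq1$. Consider the curves $E\in\cE(X)$ with good ordinary reduction at $p$ which have a non-torsion point $P\in E(\QQ)$ with
$$h_p(P)=0\quad\text{and}\quad\hat h(P)\leq T.$$
They have $\ll_\varepsilon p^{28}T^6X^\varepsilon$ distinct $j$-invariants.
\end{theorem}

\begin{proof}
We may ignore $j=0$ and $j=1728$, and so assume $AB\neq0$. Let $c_\ell$ denote the Tamagawa numbers, and set
$$P_1:=\Big(\#E(\FF_p)\prod_\ell c_\ell\Big)P,\qquad P_2:=(p-1)P_1.$$
Formula (\ref{height formula}) applies to both points, and both have $p$-adic height zero. In both cases the argument of the logarithm is therefore a $(p-1)$-st root of unity. In particular $\sigma(P_1)^{2(p-1)}\in\QQ$, and hence
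$$\sigma(P_2)^2=\psi_{p-1}(P_1)^2\,\sigma(P_1)^{2(p-1)^2}\in\QQ.$$
So the root of unity attached to $P_2$ is $\pm1$, and
$$g:=x(P_2)\sigma(P_2)^2=\pm u^{-2}\,x(P_2)\den(x_{\min}(P_2)).$$
Since $c_\ell\leq\max(4,\ord_\ell(16\Delta))$, the divisor bound gives $\prod_\ell c_\ell\ll X^\varepsilon$. We also have $h(x(P_2))\ll\hat h(P_2)+\log X$ by \cite{Sil}. It follows that
\begin{equation}\label{height bound}
h(x(P_2))+h(g)\ll p^4TX^\varepsilon.
\end{equation}

Sort the curves by the classes of $A$ and $B$ in $\QQ_p^\times/(1+p^2\ZZ_p)$. There are $\ll p^4(\log X)^2$ pairs of classes. Fix one pair, and a curve $E_{A_0,B_0}$ belonging to it. For any $E_{A,B}$ belonging to the same pair, set
$$v:=\frac{(A/A_0)^3}{(B/B_0)^2},\qquad\nu:=\frac{B/B_0}{A/A_0},\qquad
w:=\frac{v-1}{p},\qquad s:=\frac{\nu}{p\,x(P_2)}.$$
Then $v,\nu\in1+p^2\ZZ_p$ and $(A,B)=(\nu^2A_0v,\nu^3B_0v)$. Moreover $w,s\in p\ZZ_p$ and $h(w)\leq4\log X$. By Lemma \ref{basic}(i) we have $g=G(w,s)$.

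By (\ref{height bound}), the point $(w,s,g)$ lies in $\Sigma(H)$ for some $H\ll p^4TX^\varepsilon$ which is independent of the curve. The $j$-invariant of $E_{A,B}$ is determined by $w$. Theorem \ref{surface} bounds the number of $j$-invariants for this pair of classes by $O(p^{24}T^6X^\varepsilon)$. Summing over the pairs proves the theorem.
\end{proof}

\subsection{Curves of analytic rank one}\label{sec rank one}
If $E$ has analytic rank one, then $E(\QQ)$ has rank one and $\sha(E/\QQ)$ is finite, by the theorem of Gross-Zagier and Kolyvagin. Let $P_E$ be a generator modulo torsion, and let $\Omega_E$ be the real period. With the usual normalization of $\hat h$, the analytic order of the Tate-Shafarevich group is
$$\sha_{\rm an}(E):=\frac{L'(E,1)\,(\#E(\QQ)_{\rm tors})^2}{\Omega_E\,\hat h(P_E)\prod_\ell c_\ell}.$$

\begin{theorem}\label{main}
Consider the curves $E\in\cE(X)$ of analytic rank one with $\sha_{\rm an}(E)\geq1$. All but $O(X^{5/6-1/100})$ of them satisfy $\Reg_p(E)\neq0$ for every prime $p$ of good ordinary reduction with $5\leq p\leq X^{1/4000}$.
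\end{theorem}

\begin{proof}
We first discard three sets of curves.
\begin{itemize}
\item There are $O(X^{1/2})$ curves with $AB=0$.
\item By Theorem \ref{moment} and the non-negativity of its terms, there are $O(X^{79/96+\varepsilon})$ curves of analytic rank one with $L'(E,1)>X^{5/96}$.
\item For $AB\neq0$, write $(A,B)=(d^2A_1,d^3B_1)$ with $d\geq1$ maximal. The number of curves with $d>X^{1/384}$ is $\ll\sum_{d>X^{1/384}}X^{5/6}d^{-5}\ll X^{79/96}$.
\end{itemize}
These are acceptable, since $79/96<5/6-1/100$. The $j$-invariant determines $(A_1,\pm B_1)$. Hence at most $2X^{1/384}$ of the remaining curves share a $j$-invariant.

For $E\in\cE(X)$ we have
$$\Omega_E\gg\int_{2X^{1/6}}^\infty\frac{dx}{\sqrt{x^3+Ax+B}}\gg X^{-1/12}.$$
Also $\#E(\QQ)_{\rm tors}\leq16$, by Mazur's theorem. So the inequality $\sha_{\rm an}(E)\geq1$ gives
$$\hat h(P_E)\ll X^{1/12+5/96}=X^{13/96}$$
for the remaining curves. If $\Reg_p(E)=0$, then $h_p(P_E)=0$. We apply Theorem \ref{count} and sum over $p$. The number of remaining curves for which this happens is
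$$\ll X^{\frac1{384}+\frac{29}{4000}+\frac{78}{96}+\varepsilon}\ll X^{0.8224}.$$
Since $5/6-1/100>0.8233$, the theorem follows.
\end{proof}

The hypothesis on $\sha_{\rm an}$ is removed by the following result.

\begin{theorem}[{\cite[Theorem 1.1]{OAI}}]\label{bsd}
Let $E$ be an elliptic curve over $\QQ$. Suppose that its $q^\infty$-Selmer group has corank $r\in\{0,1\}$ for some prime $q$. Then the rank and the analytic rank of $E$ are equal to $r$, the group $\sha(E/\QQ)$ is finite, and the Birch and Swinnerton-Dyer leading term formula holds exactly.
\end{theorem}

\begin{corollary}\label{main cor}
All but $O(X^{5/6-1/100})$ of the curves $E\in\cE(X)$ of analytic rank one satisfy Schneider's conjecture at every prime $p$ of good ordinary reduction with $5\leq p\leq X^{1/4000}$. The exceptions form a proportion $O(X^{-1/100})$ of the curves of analytic rank one.
\end{corollary}

\begin{proof}
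A curve of analytic rank one has Selmer corank one. So Theorem \ref{bsd} gives $\sha_{\rm an}(E)=\#\sha(E/\QQ)\geq1$, and Theorem \ref{main} applies. The last assertion follows from \cite{BSk}.
\end{proof}

\section{Applications}\label{sec app}

\subsection{A conjecture of Mazur, Tate and Teitelbaum}
Let $E$ have good ordinary reduction at $p$. Let $\alpha$ be the unit root of Frobenius, and let $L_p(E,s)$ be the cyclotomic $p$-adic $L$-function. With the normalizations of \cite{MTT}, the conjecture of Mazur, Tate and Teitelbaum asserts that $\ord_{s=1}L_p(E,s)$ is the rank of $E(\QQ)$, and that the leading coefficient is
\begin{equation}\label{pbsd}
(1-\alpha^{-1})^2\cdot\frac{\#\sha(E/\QQ)\prod_\ell c_\ell}{(\#E(\QQ)_{\rm tors})^2}\cdot\Reg_p(E).
\end{equation}

\begin{corollary}\label{MTT}
Fix $p\geq5$. The conjecture holds for all but $O_p(X^{5/6-1/100})$ of the curves in $\cE(X)$ with good ordinary reduction at $p$ and analytic rank at most one. Among all curves with good ordinary reduction at $p$, those which satisfy the conjecture have lower density at least $19/24$.
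\end{corollary}

\begin{proof}
Suppose that $E$ has analytic rank $r\leq1$. By the interpolation formula and the theorem of Perrin-Riou \cite{PR}, $L_p(E,s)$ vanishes to order at least $r$ at $s=1$. Its $r$-th Taylor coefficient is (\ref{pbsd}), with the analytic order of $\sha$ in place of its order (see \cite[Theorem A]{Dis}). The two orders agree by Theorem \ref{bsd}. The coefficient is non-zero when $r=0$. When $r=1$, it is non-zero outside the exceptional set of Corollary \ref{main cor}. This proves the first assertion.

Good ordinary reduction at $p$ is a condition on $(A,B)$ modulo $p$. By Bhargava and Shankar \cite{BSh}, the average order of the $5$-Selmer group in such a family is $6$. Hence this order is at least $25$ on a set of upper density at most $5/24$. The other curves have $5^\infty$-Selmer corank at most one. By Theorem \ref{bsd}, they have analytic rank at most one.
\end{proof}

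\subsection{A conjecture of Mazur}
Let $K$ be an imaginary quadratic field. Mazur's growth number conjecture \cite[\S18]{Maz} predicts in particular the following: if $E$ has good ordinary reduction at $p$, then its $p^\infty$-Selmer corank is bounded in every $\ZZ_p$-extension of $K$ other than the anticyclotomic one. Kundu and Lei \cite{KL} showed, under additional hypotheses, that in rank one this follows from the non-vanishing of the $p$-adic height. We include a short argument with Bockstein maps.

\begin{corollary}\label{growth}
Fix $K$ and a prime $p\geq5$ which is unramified in $K$. Consider the curves $E\in\cE(X)$ with good ordinary reduction at $p$ and $\ord_{s=1}L(E/K,s)=1$. For all but $O_{K,p}(X^{5/6-1/100})$ of them, the $p^\infty$-Selmer corank is bounded in every non-anticyclotomic $\ZZ_p$-extension of $K$.
\end{corollary}

\begin{proof}
Let $E^K$ be the quadratic twist of $E$ by $K$. It has height $O_K(X)$ and good ordinary reduction at $p$. One of $E$ and $E^K$ has analytic rank one, and the other has analytic rank zero. Thus $\sha(E/K)$ is finite, and $E(K)\otimes\QQ$ is spanned by an eigenvector $P$ of complex conjugation. By Corollary \ref{main cor}, applied to both curves, we may assume that the cyclotomic height of $P$ is non-zero.

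The height $h_\chi(P)$ attached to a continuous homomorphism $\chi:\operatorname{Gal}(\overline K/K)\to\QQ_p$ is linear in $\chi$. It is also equivariant for $\operatorname{Gal}(K/\QQ)$ (see \cite[\S2.1]{Dis}), so it vanishes when $\chi$ is anticyclotomic. The space of all $\chi$ is two-dimensional. Hence $h_\chi(P)\neq0$ for every $\chi$ outside the anticyclotomic line.

Let $K_\infty$ be the $\ZZ_p$-extension cut out by such a $\chi$, and consider the Selmer complex of $T_pE$ over its Iwasawa algebra. Its first Bockstein map is $h_\chi$ up to sign \cite[Theorem 11.3.9]{Nek}, so it is an isomorphism after inverting $p$. By the description of cohomology in terms of Bockstein maps (\cite[\S11.6]{Nek}; see also \cite[\S2.3]{San}), the cohomology of the complex is torsion. Its specializations at all but finitely many characters of finite order are therefore acyclic after inverting $p$. Since the reduction at $p$ is good and ordinary, these specializations compute the Bloch-Kato Selmer groups of the corresponding twists. So only finitely many characters contribute to the Selmer corank in $K_\infty/K$.
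\end{proof}

\end{document}
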